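\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title{Consensus in the rewire-to-same evolving voter model on sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\al}{\alpha}
\newcommand{\vf}{\varphi}

\begin{document}
\maketitle

\begin{abstract}
We use empirical measures weighted by adaptive connections to prove that, in the rewire-to-same evolving voter model on a sparse Erd\H{o}s--R\'enyi graph, one opinion takes over all but a vanishing fraction of the vertices. The rewiring probability $\al\in(0,1)$ and the mean degree $L$ are fixed, with $\al^2(1-\al)L$ larger than an absolute constant. This establishes, for large mean degree, the consensus phase conjectured by Durrett et al.\ in 2012. We also identify the limit law of the absorption time.
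\end{abstract}
\vspace{0.7em}
\begin{center}
{\bf AMS subject classification:} 60K35, 05C80, 82C22, 91D30
\end{center}

\noindent{\bf Keywords:} evolving voter model, adaptive networks, weighted empirical measures, sparse random graphs, consensus, fragmentation

\section{Introduction and main result}

This paper defines weighted empirical measures, similar to those of \cite{R}, for the evolving voter model and uses them to prove that the model has a consensus phase on graphs of bounded mean degree. In this model two linked agents who disagree either imitate one another or, with probability $\al$, break their link. It is one of the simplest systems in which states and connections drive each other, see the survey \cite{survey}, yet most of what is known about it comes from simulations and moment closures.

The model goes back to Holme and Newman \cite{HN}. Durrett et al.\ \cite{D8} studied two opinions on a sparse Erd\H{o}s--R\'enyi graph and compared two rules: the broken link is reattached either to an arbitrary vertex (rewire-to-random) or to a like-minded one (rewire-to-same). They conjectured that for large $\al$ the network splits quickly under both rules, while below a critical value the dynamics lasts for order $N^2$ steps and the rules behave differently. Under rewire-to-random a positive fraction of the minority should survive, whereas under rewire-to-same one opinion should take over almost the whole network.

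The main rigorous result is due to Basu and Sly \cite{BS}, who start from the dense graph $G(N,1/2)$ and take $1-\al=\beta/N$. They prove fast splitting for small $\beta$ and survival of the minority under rewire-to-random. They also show that the minority fraction drops to $\varepsilon$ before absorption provided $\beta>\beta_*(\varepsilon)$. As $\beta_*$ depends on $\varepsilon$, this does not give consensus for any fixed $\beta$. The final state of the rewire-to-same model and the case of sparse graphs are among the open questions in \cite[Section 8]{BS}. For mean degree $N^a$, $0<a<1$, fast splitting and survival of the minority under rewire-to-random were obtained in \cite{BDZ}. Voter models with other edge dynamics are treated in \cite{AHR}, \cite{ABHHQ}. We are not aware of a published proof of the consensus phase.

We use the formulation of \cite{BS}, which allows parallel edges but no loops. A state consists of a multigraph on $V=\{1,\dots,N\}$ with $m$ labelled edges and of opinions $X_i(t)\in\{0,1\}$. An edge is \emph{discordant} if its ends hold different opinions and \emph{concordant} otherwise. Step $t$ leads from time $t$ to time $t+1$. In this step a discordant edge is \emph{selected} uniformly at random, one of its two ends $i$ is chosen uniformly as the \emph{root}, and then
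\begin{equation}\label{model}
\begin{array}{ll}
(i) & \mbox{with probability $q:=1-\al$ the root changes its opinion (it \emph{flips});}\\
(ii) & \mbox{with probability $\al$ the edge is \emph{rewired}: it leaves its other end and joins $i$}\\
 & \mbox{to a \emph{target} chosen uniformly from $\{j\neq i: X_j(t)=X_i(t)\}$.}
\end{array}
\end{equation}
We write $w_{ij}(t)$ for the number of edges between $i$ and $j$, $D_i(t)$ for the degree of $i$, $d_i(t)$ for the number of discordant edges at $i$, and $Z(t)$ for the total number of discordant edges. Further, $N_1(t)=\sum_iX_i(t)$ and $N_*(t)=\min\{N_1(t),N-N_1(t)\}$. The chain stops at
\[
\tau=\min\{t: Z(t)=0 \mbox{ or } N_*(t)\le 1\}.
\]

Up to time $\tau$ the process $N_1$ is a lazy simple random walk. Hence the whole problem is to show that the discordant edges do not run out while the minority is still large. With $L$ and $\al$ fixed and the minority fraction tending to zero, there is no small parameter which would keep the graph close to a known random graph. We therefore prove that \emph{every} nearly fragmented state is unstable, as long as its degrees are moderate and its small subgraphs are sparse. Linear instability of the fragmented state was used by B\"ohme and Gross \cite{BG} to approximate the transition point. Our argument may be read as a rigorous version of that idea which is uniform in the graph.

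The uniformity comes from a weighted measure resembling that of \cite{R}. There, the mean-field theory of \cite{JPS} is extended to adaptive weights by studying $\frac1N\sum_{i,j}w_{ji}\delta_{X_i}$, in which each agent is counted with its total influence on the others. The evolution of such measures closes, in a non-conservative form, because all weights issued by an agent change at a common rate determined by that agent. The voter model has the same structure close to absorption. If a vertex has flipped, its edges to former allies who have never flipped are removed at a rate which depends on its own opinion only. We count every flipped vertex with the influence carried by these edges and test the resulting measure against an explicit function. This gives an observable which vanishes at absorption, but which grows once it has been seeded. No theorem of \cite{R} or \cite{JPS} is applied, since their assumption of vanishing individual weights fails at bounded degree.

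The paper is arranged as follows. The assumptions and the main result are stated below. In Chapter 2 we show that sparsity of the graph propagates in time. Chapter 3 introduces the weighted empirical measure, proves the instability and ends with the proof of Theorem \ref{main}. Four technical proofs are deferred to the Appendix in Chapter 4.

We fix $\al\in(0,1)$, $L>0$ and $u\in(0,1)$, and we consider deterministic initial states such that
\begin{gather}
\frac{2m}{N}\to L,\qquad \max_i D_i(0)\le\log N, \label{asdeg}\\
\mbox{every set of $k\le N^{9/10}$ vertices spans at most $2k$ edges at time $0$,}\label{assp}\\
\frac{N_1(0)}{N}\to u,\qquad Z(0)\ge \frac{N}{\log N}.\label{asop}
\end{gather}
Our condition on the parameters is
\begin{equation}\label{aspar}
\al^2(1-\al)L\ge 25000 .
\end{equation}

\begin{remark}\label{ER}
The initial state of \cite{D8} is the graph $G(N,L/N)$ with independent Bernoulli$(u)$ opinions. It satisfies (\ref{asdeg})--(\ref{asop}) with probability tending to one. This is standard for (\ref{asdeg}) and (\ref{asop}). As to (\ref{assp}), the expected number of sets of size $k$ spanning at least $2k$ edges is at most $(eN/k)^k(ek/4)^{2k}(L/N)^{2k}\le(2L^2k/N)^k$, and the sum of these bounds over $k\le N^{9/10}$ tends to zero.
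\end{remark}

\begin{remark}
Condition (\ref{aspar}) holds for every $\al\in(0,1)$ once $L$ is large. For a given large $L$ it covers $CL^{-1/2}\le\al\le1-C/L$ with an absolute constant $C$. We have not optimized the constants. Our result does not reach the mean degree $4$ simulated in \cite{D8}, nor the smallest values of $\al$, and it does not show that the transition is sharp.
\end{remark}

Throughout the paper
\[
\gamma=10^{-6},\qquad \rho=N^{\gamma},\qquad \Gamma=N^{1/100},\qquad T=\lfloor N^{9/10}\rfloor,\qquad \tau_*=\min\{t\le \tau:N_*(t)<N/\rho\},
\]
with $\min\emptyset=\infty$. The positive constants $c,C$ depend only on $\al$ and $L$, the number $N$ is sufficiently large, and $(\F_t)$ is the natural filtration. A statement holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-A})$ for every $A$.

\begin{theo}\label{main}
Assume (\ref{asdeg})--(\ref{aspar}). Then, for $N$ large enough,
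\begin{equation}\label{cons}
\p(\tau<\tau_*)\le N^{-3},\qquad \E N_*(\tau)\le 2N^{1-\gamma}.
\end{equation}
Moreover, $N_1(\tau)/N$ converges in law to a Bernoulli$(u)$ variable, and $(1-\al)\tau/N^2$ converges in law to the exit time from $(0,1)$ of a standard Brownian motion started at $u$.
\end{theo}

By Remark \ref{ER} and conditioning on the initial state, both limits in law hold for the Erd\H{o}s--R\'enyi initial state as well. In particular, its final minority fraction tends to zero in probability.

\section{Propagation of sparsity}

Here we show that the edges cannot condense on few vertices while both opinions are well represented. As in \cite{BS}, we stop the process when a degree becomes too large and prove that this does not happen. We do not need any mixing of the opinions, and (\ref{aspar}) is not used.

\begin{theo}\label{sparse}
Assume (\ref{asdeg}) and (\ref{assp}). With probability at least $1-N^{-7}$, for all $t\le\min\{\tau,\tau_*,N^3\}$ we have $\max_iD_i(t)\le\Gamma$ and
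\begin{equation}\label{sp}
\mbox{every set of $k\le N^{9/10}$ vertices spans at most $12k$ edges at time $t$.}
\end{equation}
\end{theo}

The proof needs several auxiliary results. The first is a standard martingale estimate (cf.\ \cite{Fr}), whose short proof is recalled in the Appendix.

\begin{lemma}\label{conc}
Let $Y_t=\sum_{r<t}\xi_r$, where $\xi_r\in[0,\beta]$ is measurable at time $r+1$ with respect to some filtration $(\mathcal G_r)$, and let $\hat Y_t=\sum_{r<t}\E[\xi_r|\mathcal G_r]$ be its compensator. For $h>0$, with probability at least $1-2e^{-h}$,
\begin{equation}\label{two}
Y_t\le2\hat Y_t+\beta h\quad\mbox{and}\quad \hat Y_t\le 2Y_t+2\beta h\qquad\mbox{for all }t.
\end{equation}
If $\beta=1$ and $k\ge\lambda>0$, then
\begin{equation}\label{poisson}
\p(Y_t\ge k\mbox{ and }\hat Y_t\le\lambda\mbox{ for some }t)\le(e\lambda/k)^k .
\end{equation}
\end{lemma}

Unless stated otherwise, we apply (\ref{two}) with $h=\rho$ to polynomially many processes started at deterministic times. All these inequalities then hold simultaneously w.o.p.

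Let $\zeta$ be the minimum of $\tau$, $\tau_*$, $N^3$ and the first time at which some degree exceeds $\Gamma$. In this chapter all processes are stopped at $\zeta$. For $s\le t\le\zeta$ we define the activity of a vertex $i$ by
\[
\Lambda_i=\Lambda_i(s,t)=\sum_{s\le r<t}\frac{d_i(r)}{2Z(r)} .
\]
Among the steps in $[s,t)$, let $S_i$ count those in which the selected edge is incident to $i$, $F_i$ those in which $i$ flips, $O_i$ those in which $i$ loses an edge, and $G_i$ those in which $i$ is the target. Thus $D_i(t)=D_i(s)+G_i-O_i$. Finally, put $\Theta(H)=\lceil 8NH/\al\rceil$.

\begin{lemma}\label{counts}
W.o.p., for all $i$ and $s\le t\le\zeta$,
\begin{equation}\label{basic}
G_i\le\frac{2\rho(t-s)}{N}+\rho,\quad S_i\le4\Lambda_i+\rho,\quad O_i\ge c\Lambda_i-\rho,\quad \Lambda_i\le C(D_i(s)+G_i+\rho).
\end{equation}
Furthermore,
\begin{equation}\label{active}
F_i\ge cH\qquad\mbox{whenever } H\ge\rho^2,\ \ t-s=\Theta(H)\ \mbox{ and }\ D_i(t)\le H .
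\end{equation}
\end{lemma}

The proof is in the Appendix. Estimate (\ref{active}) says that a vertex which does not accumulate edges must flip often. We apply it to the two smallest trees, an edge and a path of length two.

\begin{lemma}\label{age}
W.o.p., every edge is rewired during every interval $[s,t)$ with $t\le\zeta$ and $t-s=\Theta_*:=\Theta(\rho^2\Gamma)$.
\end{lemma}
\begin{proof}
Fix $s$ and an edge, and let $i,j$ be its ends at time $s$. Consider the steps $r\ge s$ at which the edge is discordant and has not been rewired since time $s$. Let $Y$ count those in which $i$ or $j$ flips, and $Y^\circ$ those in which the edge is rewired. The conditional probability of the first event is at most $\Gamma/Z(r)$, and that of the second is $\al/Z(r)$. Since $Y^\circ\le1$, Lemma \ref{conc} gives $\hat Y\le(\Gamma/\al)\hat Y^\circ\le C\rho\Gamma$, and hence $Y\le C\rho\Gamma$.

If the edge stays in place until time $t$, every flip of $i$ or $j$ switches it between discordant and concordant. Then $Y_t\ge(F_i-1)/2\ge c\rho^2\Gamma$ by (\ref{active}), which is a contradiction.
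\end{proof}

\begin{lemma}\label{mixing}
With probability at least $1-CN^{-8}$, for all $t\le\zeta$ property (\ref{sp}) holds and
\begin{equation}\label{PQ}
\sum_{i\in P,\,j\in Q}w_{ij}(t)\le\frac{\rho^5\Gamma|P||Q|}{N}+3\rho(|P|+|Q|)\qquad\mbox{for all }P,Q\subset V .
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{age}, at time $t$ each edge is either in its initial position or was put in its present position during $[(t-\Theta_*)_+,t)$. On this interval $\Lambda_i\le C\rho^3\Gamma$ for all $i$, by (\ref{basic}). Let $Y(P,Q)$ count the rewirings in this interval with root in $P$ and target in $Q$. Before $\zeta$ the target is chosen among at least $N/(2\rho)$ vertices, so
\[
\hat Y(P,Q)\le\sum_{i\in P}\Lambda_i\,\frac{2\rho|Q|}{N}\le\frac{C\rho^4\Gamma|P||Q|}{N}.
\]
We apply (\ref{two}) with $h=\rho(|P|+|Q|)$, which permits a union bound over all nonempty $P$ and $Q$. The left hand side of (\ref{PQ}) is at most $|P|\log N+Y(P,Q)+Y(Q,P)$, and (\ref{PQ}) follows.

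Now let $|P|=k$ with $2\le k\le N^{9/10}$, so that $\Gamma^2\le(N/k)^{1/5}$. By (\ref{poisson}), the probability that $Y(P,P)\ge10k$ and $\hat Y(P,P)\le\Gamma^2k^2/N$ is at most $(\Gamma^2k/N)^{10k}\le(k/N)^{8k}$. There are at most $(N/k)^{2k}$ such sets, and $(k/N)^{6k}\le(2/N)^{12}$. Summing over $k$ and over $t\le N^3$ we get $CN^{-8}$. Together with (\ref{assp}) this proves (\ref{sp}).
\end{proof}

\begin{lemma}\label{cherry}
Let $\rho^2\le H\le\Gamma$. W.o.p.\ the following holds for all $i$ and all $t=s+\Theta(H)\le\zeta$. If at time $s$ at least $\rho^3H$ edges join $i$ to vertices whose degree is at most $H$ at both times $s$ and $t$, then $D_i(t)\le D_i(s)-H$.
\end{lemma}
\begin{proof}
At time $s$ choose, by a fixed rule, a maximal family of edge-disjoint paths $j-i-j'$ with $j\neq j'$ and $D_j(s),D_{j'}(s)\le H$. By maximality, all unused edges from $i$ to vertices of degree at most $H$ lead to a single vertex, so there are at most $H$ of them. Under the hypothesis of the lemma, at least $\rho^3H/3$ paths therefore have an end whose degree at time $t$ is at most $H$.

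Call a path intact as long as none of its edges has been rewired. Let $Y$ count the pairs (step, path) such that the path is intact, its ends disagree, and one of its ends flips. The increments of $Y$ are at most $H$. An intact path with disagreeing ends contains a discordant edge at $i$, so there are at most $d_i(r)$ such paths at time $r$. By (\ref{basic}) all ends have degree at most $C\rho H$ during $[s,t]$. Hence $\hat Y_t\le C\rho H\Lambda_i$.

On the other hand, at most $S_i\le4\Lambda_i+\rho$ paths cease to be intact. A path which stays intact and has an end $j$ with $D_j(t)\le H$ contributes at least $(F_j-1)/2\ge cH$ to $Y_t$, by (\ref{active}). Thus
\[
cH\big(\rho^3H/3-4\Lambda_i-\rho\big)\le Y_t\le C\rho H\Lambda_i+\rho H ,
\]
which yields $\Lambda_i\ge c\rho^2H$. By (\ref{basic}) we get $O_i\ge c\rho^2H$ and $G_i\le C\rho H$, so $O_i-G_i\ge H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
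Set $H_k=\rho^{4k}\Gamma^{3/4}$ for $0\le k\le200$ and note that $H_{200}<\Gamma$. We work on the event that the conclusions of Lemmas \ref{counts}--\ref{cherry} hold, the last one for each $H_k$. Let
\[
M_k=\max_{t\le\zeta}\#\{i:D_i(t)>H_k\},\qquad\mbox{so that}\quad M_k\le M_0\le CN\Gamma^{-3/4}.
\]
We claim that $M_{k+1}\le\Gamma^{-1/2}M_k$. Since $\Gamma^{100}=N$, this gives $M_{200}=0$. Then no degree exceeds $\Gamma$ up to and including time $\zeta$, so $\zeta=\min\{\tau,\tau_*,N^3\}$ and the theorem follows from Lemma \ref{mixing}.

Fix $k<200$, write $H=H_k$ and $s_l=l\Theta(H)$. For a block $[s_{l-1},s_l]\subset[0,\zeta]$ let $Q$ be the set of vertices whose degree exceeds $H$ at time $s_{l-1}$ or at time $s_l$. Then $|Q|\le2M_k$. Call a vertex \emph{shielded} in this block if it has at least $\rho^3H$ edges into $Q$ at time $s_{l-1}$. By (\ref{PQ}), the set $P$ of shielded vertices satisfies
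\[
\rho^3H|P|\le C\rho^5\Gamma^{1/4}|P|+3\rho|P|+6\rho M_k,\qquad\mbox{whence}\quad |P|\le\frac{8M_k}{\rho^2H}.
\]

Suppose that $D_i(t)>H_{k+1}=\rho^4H$, where $t\le\zeta$ and $s_l\le t<s_{l+1}$. A degree grows by at most $C\rho H$ within a block, so $D_i(s_l)\ge3\rho^3H$. If $l\ge1$, then also $D_i(s_{l-1})\ge2\rho^3H$. If, in addition, $i$ is not shielded in $[s_{l-1},s_l]$, then Lemma \ref{cherry} gives $D_i(s_{l-1})\ge D_i(s_l)+H$, and we may repeat the argument one block earlier. The iteration cannot reach time $0$, because $D_i(0)\le\log N$. It cannot be carried out $\lceil\Gamma/H\rceil$ times either, because the degrees are at most $\Gamma$ before $\zeta$. Hence $i$ is shielded in one of the last $\lceil\Gamma/H\rceil$ blocks completed by time $t$. Consequently
\[
M_{k+1}\le\frac{2\Gamma}{H}\cdot\frac{8M_k}{\rho^2H}\le\Gamma^{-1/2}M_k. \qedhere
\]
\end{proof}

\section{Weighted empirical measures and the instability of fragmented states}

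By Theorem \ref{sparse}, if the chain stops before $\tau_*$, then with high probability it was in a state of the following kind $T$ steps earlier.

\begin{defi}
A state is \emph{regular} if all degrees are at most $\Gamma$, property (\ref{sp}) holds, $N_*\ge N/\rho$ and $Z\le\Gamma T$.
\end{defi}

\begin{prop}\label{nodeath}
Assume (\ref{aspar}) and $2m/N\to L$. If the chain starts from a regular state, then $\p(\tau=T)\le N^{-7}$.
\end{prop}

In Sections 3.1--3.4 we prove this proposition, and time $0$ refers to the regular state. We first construct weights which single out a well connected part of the graph, called the core. Then we define the weighted empirical measure and use it to show that absorption at time $T$ is possible only if very few vertices of the core flip. Finally, we show that $T$ steps cannot pass without many such flips.

\subsection{Weights adapted to the graph}

Put $\sigma_i=X_i(0)$. A vertex is \emph{fresh} as long as it has not flipped, and $U(t)$ denotes the set of vertices which are not fresh at time $t$. Since $|U(t)|\le T$ for $t\le T$, each opinion is held by more than $N/(2\rho)+1$ fresh vertices at these times. In particular, $\tau=T$ implies $Z(T)=0$, and a given vertex is the target of a given step with conditional probability at most $\rho/N$.

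Let $\vartheta$ be the first time $t$ such that $t=T$, or $Z(t)=0$, or some vertex has been the target $100$ times. Then
\begin{equation}\label{degwin}
D_i(t)\le D_i(0)+100\le2\Gamma\qquad\mbox{for }t\le\vartheta .
\end{equation}
Let $\mathcal E$ be the event that $\tau=T$ and no vertex is the target $100$ times. On $\mathcal E$ we have $\vartheta=T$. By (\ref{poisson}) with $\lambda=\rho T/N\le N^{-0.09}$ and a union bound over the vertices,
\begin{equation}\label{E}
\p(\tau=T)\le\p(\mathcal E)+N^{-8}.
\end{equation}

Let $a_{ij}$ be the number of concordant edges between $i$ and $j$ at time $0$, and set
\[
b=\frac{\al L}{12},\qquad b_j=D_j(0)+b .
\]
Condition (\ref{aspar}) is used only through its two consequences
\begin{equation}\label{b}
b\ge101+\frac4q,\qquad \frac{96}{b}\le\frac{\al}{18}.
\end{equation}

\begin{lemma}\label{weights}
There exists $f\in[1/N,1]^V$ such that $\#\{j:f_j=1\}\ge cN/\Gamma$ and the numbers $g_{ji}:=\min\{f_i,2f_j\}$ satisfy
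\begin{equation}\label{sub}
\sum_ia_{ij}g_{ji}\ge\Big(1-\frac\al6\Big)b_j\Big(f_j-\frac1N\Big)\qquad\mbox{for all }j\in V.
\end{equation}
\end{lemma}

The proof is given in the Appendix. We write $f(U)=\sum_{i\in U}f_i$. We also fix an opinion $\sigma_*$ for which the \emph{core}
\[
\mathcal K=\{j:f_j=1,\ \sigma_j=\sigma_*\}
\]
has at least $cN/\Gamma$ elements.

\subsection{The weighted empirical measure: definition and properties}

\begin{defi}
An edge is \emph{old} if it was concordant at time $0$ and has not been rewired. An edge becomes a \emph{bridge} of $j$ when it is rewired with root $j$ to a fresh target, at a moment when $j$ has flipped exactly once. It remains a bridge until it is selected again or its target flips.
\end{defi}

Thus an old edge joins two vertices with the same initial opinion, while a bridge of $j$ leads to a fresh vertex whose opinion differs from $\sigma_j$. Let $k_j(t)$ be the number of flips of $j$ before time $t$, and let $n_j(t)$ be the number of its bridges. The influence of $j$ is
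\[
W_j(t)=\sum_{i\notin U(t)}g_{ji}\,\#\{\mbox{old edges between $j$ and $i$ at time }t\},
\]
and it satisfies
\begin{equation}\label{Wb}
W_j(t)\le2f_jD_j(0)\le2b_jf_j .
\end{equation}
We put the influence into the empirical measure:
\[
\mu(t)=\sum_{j\in U(t)}\frac{W_j(t)}{b_j}\,\delta_{(k_j(t),\,n_j(t))} .
\]
With $\kappa=1-q/2$, we test $\mu(t)$ against the function
\[
\vf(1,n)=2-\frac{2\kappa^n}{2+\al},\qquad \vf(2,n)=1-\kappa^n,\qquad \vf(3,n)=1,\qquad \vf(k,n)=0\ \mbox{ for }k\ge4,
\]
and we define
\[
\Psi(t)=\int\vf\,d\mu(t)=\sum_{j\in U(t)}\psi_j(t),\qquad \psi_j(t)=\frac{W_j(t)}{b_j}\,\vf(k_j(t),n_j(t)).
\]
The function $\vf$ takes values in $[0,2]$ and is nondecreasing in $n$. A direct computation shows that
\begin{gather}
q\big(\vf(2,n)-\vf(1,n)\big)+\al\big(\vf(1,n+1)-\vf(1,n)\big)=-q,\label{id1}\\
\frac q2\,\vf(3,n-1)+\kappa\,\vf(2,n-1)=\vf(2,n)\quad(n\ge1),\label{id2}\\
\vf(1,0)=1+\frac{\al}{2+\al}\ge1+\frac\al3.\label{id3}
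\end{gather}
The excess over $1$ in (\ref{id3}) is the source of the instability. A vertex which flips and flips back may have built bridges in the meantime, and these may flip it again.

Clearly $\Psi(0)=0$. Moreover,
\begin{equation}\label{vanish}
Z(t)=0\quad\mbox{implies}\quad\Psi(t)=0 .
\end{equation}
Indeed, if $k_j\in\{1,3\}$, then all edges counted in $W_j$ are discordant, so $W_j=0$. If $k_j=2$, then all bridges of $j$ are discordant, so $\vf(k_j,n_j)=\vf(2,0)=0$.

We say that a bridge is \emph{hit} if its target flips at a step in which this bridge is not the selected edge. Let $R$ be the sum of $f_j$ over all hits of bridges of $j$ before time $T$ and over all $j$.

\begin{lemma}\label{hits}
W.o.p., on $\mathcal E$ we have $R\le\dfrac{8\rho\Gamma T}{N}f(U(T))+100\rho$.
\end{lemma}

The proof reveals the target of a bridge only when it is needed. It can be found in the Appendix.

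\subsection{Instability estimate}

\begin{prop}\label{instab}
W.o.p., on $\mathcal E$ we have $f(U(T))\le\Gamma\sqrt N$.
\end{prop}
\begin{proof}
We split the change of $\Psi$ at step $t<\vartheta$ into two stages.

In the first stage we update the terms $\psi_j$, $j\in U(t)$, as if the set of fresh vertices did not change. The selected edge ceases to be a bridge. If it is rewired, it ceases to be old and may become a new bridge. If a vertex $j\in U(t)$ flips, $k_j$ increases by one. Denote the resulting changes by $\Delta_j$ and put $\Delta(t)=\sum_j\Delta_j$. Only the two ends of the selected edge contribute and $0\le\psi_j\le4$ by (\ref{Wb}), so $|\Delta(t)|\le8$.

The second stage takes place only if step $t$ is the first flip of some vertex $i$. Then the old edges leading to $i$ are deleted from all $W_j$, the remaining bridges with target $i$ are hit, and the term $\psi_i$ is added.

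\medskip
\noindent\emph{First stage.} Fix $j\in U(t)$ and write $W,n,d$ for $W_j(t),n_j(t),d_j(t)$. Each discordant edge is selected with a prescribed root with probability $1/(2Z(t))$. For brevity, let $\mathcal D[\,\cdot\,]=2Z(t)\,\E[\,\cdot\,|\F_t]$.

Let $k_j=1$, and denote by $W',\vf'$ the values of $W,\vf$ after the first stage. Then
\[
b_j\Delta_j=W(\vf'-\vf)-(W-W')\vf'\ge W(\vf'-\vf)-2(W-W').
\]
Every edge counted in $W$ is discordant and is rewired with probability $\al/Z(t)$, so $\mathcal D[W-W']=2\al W$. The bridges of $j$ are concordant and cannot be selected. Let $\pi\ge1-2\rho T/N$ be the probability that a rewiring with root $j$ has a fresh target. By (\ref{id1}) and the bound $\al(\vf(1,n+1)-\vf(1,n))\le q$,
\[
\mathcal D[\vf'-\vf]=d\Big[q\big(\vf(2,n)-\vf(1,n)\big)+\al\pi\big(\vf(1,n+1)-\vf(1,n)\big)\Big]\ge-qd-q(1-\pi)d .
\]
Here $(1-\pi)d\le4\rho\Gamma T/N\le1$. Using (\ref{degwin}) and (\ref{b}) we arrive at
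\[
\mathcal D[\Delta_j]\ge-\frac{qW}{b_j}\Big(d+1+\frac4q\Big)\ge-qW .
\]

Let $k_j=2$. The edges counted in $W$ are concordant, so $W$ does not change. If a bridge of $j$ is selected, then $j$ flips with probability $q/2$, and otherwise $j$ only loses this bridge. By (\ref{id2}) the mean change is zero. If another edge is selected, $\vf$ either stays the same or increases to $1$. Hence $\mathcal D[\Delta_j]\ge0$.

Let $k_j=3$. Now $\mathcal D[\vf'-\vf]=-qd$ and $\mathcal D[W-W']=2\al W$, so again $\mathcal D[\Delta_j]\ge-qW$. For $k_j\ge4$ nothing changes.

If $k_j\in\{1,3\}$, an old edge from $j$ to a fresh vertex $i$ is a discordant edge at $i$. Since $g_{ji}\le f_i$,
\[
\mathcal D\big[f(U(t+1))-f(U(t))\big]=q\sum_{i\notin U(t)}f_id_i(t)\ge q\sum_{j:\,k_j\in\{1,3\}}W_j(t).
\]
Therefore $f(U(t))+\sum_{r<t}\Delta(r)$, stopped at $\vartheta$, is a submartingale which starts from $0$ and has increments bounded by $9$. By the Azuma--Hoeffding inequality, w.o.p.\ on $\mathcal E$,
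\begin{equation}\label{stage1}
\sum_{t<T}\Delta(t)\ge-f(U)-\rho\sqrt N,\qquad\mbox{where } U:=U(T).
\end{equation}

\medskip
\noindent\emph{Second stage.} An old edge between two fresh vertices has always been concordant, so it cannot have been rewired. Thus the term added at the first flip of $i$, at step $t$, equals
\[
\frac{\vf(1,0)}{b_i}\Big(\sum_ja_{ij}g_{ij}-\sum_{j\in U(t)}a_{ij}g_{ij}\Big).
\]
By (\ref{sub}) and (\ref{id3}), the first sum in the bracket contributes at least $(1+\al/9)(f_i-1/N)$, because $(1+\al/3)(1-\al/6)\ge1+\al/9$.

Next, consider an edge $\{i,j\}\subset U$ which was concordant at time $0$, and let $i$ be the end whose first flip comes later. Through the second sum in the bracket this edge costs at most $2g_{ij}/b$. Through its deletion from $W_j$ it costs at most $2g_{ji}/b$. Together this is at most $8\min\{f_i,f_j\}/b$. Since $|U|\le N^{9/10}$, property (\ref{sp}) at time $0$ gives
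\[
\sum_{\{i,j\}\subset U}a_{ij}\min\{f_i,f_j\}\le\int_0^1 12\,\#\{i\in U:f_i>\lambda\}\,d\lambda=12f(U).
\]
By (\ref{b}), all these edges cost at most $96f(U)/b\le\al f(U)/18$.

Finally, a hit of a bridge of $j$ lowers $\vf(k_j,n_j)$ by at most $1$. By (\ref{Wb}) it costs at most $2f_j$.

\medskip
Adding the two stages and using (\ref{vanish}) and (\ref{stage1}), we obtain w.o.p.\ on $\mathcal E$
\[
0=\Psi(T)\ge-f(U)-\rho\sqrt N+\Big(1+\frac\al9\Big)f(U)-2-\frac{\al}{18}f(U)-2R .
\]
As $\rho\Gamma T/N\to0$, Lemma \ref{hits} now yields $f(U)\le C\rho\sqrt N\le\Gamma\sqrt N$.
\end{proof}

\subsection{Spreading of activity to the core}

\begin{prop}\label{seed}
W.o.p., on $\mathcal E$ we have $f(U(T))>\Gamma\sqrt N$.
\end{prop}
\begin{proof}
We stop all processes at $\vartheta$ and apply Lemma \ref{conc} to the finitely many counting processes introduced below. We assume that (\ref{two}) holds for all of them, that $\mathcal E$ occurs and that $f(U(T))\le\Gamma\sqrt N$, and we derive a contradiction. Note that at most $\Gamma\sqrt N$ vertices of $\mathcal K$ flip, so at least $cN/\Gamma$ of them stay fresh.

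\medskip
\noindent\emph{Step 1: local families.} A step \emph{disturbs} a vertex if this vertex is an end of the selected edge, the target, or a neighbour of the flipping vertex. By (\ref{degwin}) a step disturbs at most $C\Gamma$ vertices. A given vertex is disturbed at step $t$ with conditional probability at most $C\Gamma^2/Z(t)+\rho/N\le C\Gamma^2/Z(t)$, because $Z(t)\le m\le CN$.

We call an adapted family of sets $A(t)\subset\{i:d_i(t)\ge1\}$ \emph{local} if a vertex can enter or leave it only at a step which disturbs this vertex. On $\mathcal E$ we have $A(T)=\emptyset$. Let $Y_t(A)$ be the number of steps $r<t$ which disturb some vertex of $A(r+1)$. Let $Y'_t(A)$ be the number of pairs $(r,i)$ with $r<t$ such that step $r$ disturbs $i\in A(r)$. Put $I_t(A)=\sum_{r<t}|A(r)|/Z(r)$. Then
\begin{equation}\label{flag}
Y_t(A)\le Y'_t(A)+|A(t)|,\qquad Y'_t(A)\le C\Gamma^2\big(I_t(A)+1\big).
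\end{equation}
For the first inequality, note that a vertex which lies in $A$ after a disturbance stays there until its next disturbance or until time $t$. The second one follows from (\ref{two}) with $\beta=C\Gamma$.

Suppose that $A,A'$ are local families and that for all $t<T$ and $i\in A(t)$, with conditional probability at least $p/Z(t)$, step $t$ has root $i$ and disturbs a vertex of $A'(t+1)$. Then the compensator of $Y(A')$ at time $T$ is at least $pI_T(A)$. By (\ref{two}) and (\ref{flag}),
\begin{equation}\label{link}
I_T(A)\le Cp^{-1}\Gamma^2\big(I_T(A')+1\big).
\end{equation}

\medskip
\noindent\emph{Step 2: vertices of degree at least three.} Let $A_0$ consist of the fresh vertices of $\mathcal K$ with $d_i\ge1$. Each of them flips with probability at least $q/(2Z(t))$, and there are at most $\Gamma\sqrt N$ such flips. Hence $I_T(A_0)\le C\Gamma\sqrt N$. The table defines six further local families. For each of them it lists a move with root $i$ and the family which then contains a disturbed vertex.
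\[
\begin{array}{c|l|l|c}
 &\mbox{condition on }i&\mbox{move}&\mbox{family}\\ \hline
A_1& d_i\ge1,\mbox{ a concordant edge to a fresh vertex of }\mathcal K&\mbox{flip}&A_0\\
A_2& X_i=\sigma_*,\ d_i\ge2&\mbox{rewiring to a fresh vertex of }\mathcal K&A_1\\
A_3& X_i\neq\sigma_*,\ d_i\ge1,\ D_i-d_i\ge2&\mbox{flip}&A_2\\
A_4& X_i\neq\sigma_*,\ d_i\ge2,\ D_i-d_i\ge1&\mbox{any rewiring}&A_3\\
A_5& X_i\neq\sigma_*,\ d_i\ge3&\mbox{any rewiring}&A_4\\
A_6& X_i=\sigma_*,\ d_i\ge1,\ D_i-d_i\ge2&\mbox{flip}&A_4
\end{array}
\]
In the first row the disturbed vertex in question is the neighbour in $\mathcal K$, and in the other rows it is $i$ itself. Estimate (\ref{link}) applies with $p=c/\Gamma$ in the second row and with $p=c$ in the others.

Consider the local families $B_l(t)=\{i:d_i(t)\ge1,\ D_i(t)\ge l\}$, $l=1,2,3$. Since $B_3\subset A_2\cup\dots\cup A_6$, at most five successive applications of (\ref{link}) give $I_T(B_3)\le C\Gamma^{11}(I_T(A_0)+1)\le C\Gamma^{12}\sqrt N$. By (\ref{flag}),
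\begin{equation}\label{B3}
Y_T(B_3)\le Y_T'(B_3)\le C\Gamma^{14}\sqrt N .
\end{equation}

\medskip
\noindent\emph{Step 3: vertices of smaller degree.} A rewiring lowers $Z$ by one, and a flip of $i$ changes $Z$ by $D_i-2d_i$. Thus $Z$ increases only when a vertex of $B_3$ flips. By (\ref{B3}) the sum of all increases is at most $C\Gamma^{15}\sqrt N=o(T)$. The last quarter of $[0,T)$ contains at least $cT$ rewirings and $Z(T)=0$. Therefore
\begin{equation}\label{Zlow}
Z(t)\ge cT\qquad\mbox{for }t<3T/4 .
\end{equation}
At such times a given vertex $i$ is the target with probability at least
\[
\al\,\frac{Z(t)-d_i(t)}{2Z(t)N}\ge\frac cN .
\]
A target which belongs to $B_l(t)$ belongs to $B_{l+1}(t+1)$. For $l=2$ this, (\ref{two}) and (\ref{B3}) give
\[
\Sigma:=\sum_{t<3T/4}|B_2(t)|\le CN\big(Y_T(B_3)+\rho\big)\le C\Gamma^{14}N^{3/2}.
\]
Choose $t_0\in[T/2,3T/4)$ with $|B_2(t_0)|\le C\Sigma/T$. By (\ref{Zlow}) also $I_{t_0}(B_2)\le C\Sigma/T$, so (\ref{flag}) yields
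\[
Y_{t_0}(B_2)\le C\Gamma^{16}N^{3/2}/T\le CN^{0.76}.
\]
On the other hand, $|B_1(t)|\ge Z(t)/(2\Gamma)\ge cT/\Gamma$ for $t<T/2$. Taking $l=1$ and using (\ref{two}) once more, we get
\[
Y_{t_0}(B_2)\ge\frac{cT^2}{\Gamma N}-\rho\ge cN^{0.79}.
\]
This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nodeath}]
By Propositions \ref{instab} and \ref{seed}, w.o.p.\ the event $\mathcal E$ does not occur, and all the bounds are uniform over regular states. It remains to use (\ref{E}).
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
Every discordant edge has one end of each opinion. Hence, before $\tau$, the process $N_1$ moves up and down by one with probability $q/2$ each. From any state the mean time to absorption is thus at most $N^2/(4q)$, and the Markov property gives $\p(\tau\ge N^3)\le e^{-cN}$.

Suppose that $\tau<\min\{\tau_*,N^3\}$ and that the conclusion of Theorem \ref{sparse} holds. Then $Z(\tau)=0$, and each step changes $Z$ by at most $\Gamma$. By (\ref{asop}) we have $\tau\ge Z(0)/\Gamma>T$. At time $s=\tau-T$ we have $Z(s)\le\Gamma T$, so the state is regular. By the Markov property and Proposition \ref{nodeath},
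\[
\p(\tau<\tau_*)\le e^{-cN}+N^{-7}+\sum_{s<N^3}\p(\mbox{the state at time $s$ is regular},\ \tau=s+T)\le N^{-3}.
\]
The process $N_*$ is a concave function of the martingale $N_1$, hence a bounded supermartingale. By optional stopping,
\[
\E N_*(\tau)\le\E N_*(\min\{\tau,\tau_*\})\le N^{1-\gamma}+N\,\p(\tau<\tau_*),
\]
which completes the proof of (\ref{cons}). Since $\E N_1(\tau)=N_1(0)$, it follows that $N_1(\tau)/N$ converges in law to a Bernoulli$(u)$ variable.

Finally, continue $N_1$ after time $\tau$ as a lazy random walk with the same transition probabilities. Let $\tau'$ and $\tau''$ be its exit times from $[N/\rho,N-N/\rho]$ and from $(0,N)$, respectively. By (\ref{cons}) we have $\tau'\le\tau\le\tau''$ with probability tending to one. The steps of the walk have variance $q$. By Donsker's theorem, both $q\tau'/N^2$ and $q\tau''/N^2$ converge in law to the exit time from $(0,1)$ of Brownian motion started at $u$. The same is then true for $q\tau/N^2$.
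\end{proof}

\section{Appendix}

\subsection{Technical proofs from Chapter 2}

\begin{proof}[Proof of Lemma \ref{conc}]
By convexity, $e^{\theta\xi_r/\beta}\le1+(e^\theta-1)\xi_r/\beta$ for every real $\theta$. Therefore $\exp(\theta Y_t/\beta-(e^\theta-1)\hat Y_t/\beta)$ is a nonnegative supermartingale starting from $1$, and it ever reaches $e^h$ with probability at most $e^{-h}$. The choices $\theta=1$ and $\theta=-1$ give (\ref{two}). The choice $\theta=\log(k/\lambda)$, $h=k\theta-k$ gives (\ref{poisson}), which is trivial when $h\le0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{counts}]
The compensators of $S_i$, $F_i$ and $O_i$ are $2\Lambda_i$, $q\Lambda_i$ and $\al\Lambda_i$. Let $\nu\in[N/\rho,N]$ be the number of vertices with opinion $X_i(r)$ at time $r<\zeta$. Exactly $Z(r)-d_i(r)$ choices of the selected edge and its root allow $i$ to be the target. So $i$ is the target of step $r$ with probability
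\[
\al\,\frac{Z(r)-d_i(r)}{2Z(r)(\nu-1)}\in\Big[\frac\al N\Big(\frac12-\frac{d_i(r)}{2Z(r)}\Big),\ \frac\rho N\Big].
\]
Now (\ref{two}) gives the first three estimates in (\ref{basic}). The fourth follows from the third, because $O_i\le D_i(s)+G_i$. From (\ref{two}) we also get
\[
F_i\ge c\Lambda_i-\rho,\qquad G_i\ge\frac{\al(t-s)}{4N}-\Lambda_i-\rho .
\]
If $t-s=\Theta(H)$ and $D_i(t)\le H$, then
\[
H\ge G_i-O_i\ge G_i-S_i\ge2H-5\Lambda_i-2\rho .
\]
For $H\ge\rho^2$ this implies $\Lambda_i\ge H/6$, and (\ref{active}) follows.
\end{proof}

\subsection{Technical proofs from Sections 3.1 and 3.2}

\begin{proof}[Proof of Lemma \ref{weights}]
For $f\in[1/N,1]^V$ put $\Phi_j(f)=\sum_ia_{ij}\min\{f_i/f_j,2\}$. Consider the set of all $f$ such that, for every $j$,
\[
f_j=1/N\qquad\mbox{or}\qquad\Phi_j(f)\ge(1-\al/6)b_j .
\]
This set is nonempty and compact, and each of its elements satisfies (\ref{sub}). Let $f$ maximize $\sum_jf_j$ over it.

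If $f_j<1$, then $\Phi_j(f)\le(1-\al/6)b_j$. Otherwise we could increase $f_j$ slightly, which preserves the condition at $j$ and does not decrease $\Phi_i$ for $i\neq j$. If $f_j=1$, then $\Phi_j(f)\le D_j(0)\le\Gamma$. Since $\min\{x,2\}+\min\{1/x,2\}\ge2$ for $x>0$ and the matrix $(a_{ij})$ is symmetric,
\[
2m-2Z(0)=\sum_{i,j}a_{ij}\le\sum_j\Phi_j(f)\le\Gamma\,\#\{j:f_j=1\}+\Big(1-\frac\al6\Big)(2m+bN).
\]
We have $2m=(L+o(1))N$, $Z(0)=o(N)$ and $(1-\al/6)(1+\al/12)\le1-\al/12$. Hence $\Gamma\,\#\{j:f_j=1\}\ge(\al L/12-o(1))N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hits}]
We run the chain until $\min\{T,\tau\}$. Let $\mathcal G_t$ be generated by the following record of the steps before time $t$: the label and the ends of the selected edge, the root, the type of the step, whether it created a bridge, and the target. We leave out the targets of those steps which created the bridges still existing at time $t$. A target which is recorded at time $t$ is also recorded at time $t+1$, so $(\mathcal G_t)$ is a filtration. The opinions, the set $U(t)$, the labels and roots of the bridges, and the labels of the discordant edges at time $t$ are $\mathcal G_t$-measurable.

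We claim that, given $\mathcal G_t$, the targets of the existing bridges are independent, and that the target of a bridge of $j$ is uniform on $\{i\notin U(t):\sigma_i\neq\sigma_j\}$. To see this, take a trajectory up to time $t$ and replace these targets by arbitrary vertices from the corresponding sets. The former and the new targets have kept the same opinion since time $0$, and the bridges have not been selected since they were created. Thus we get an admissible trajectory with the same record, the same opinions and the same values $Z(r)$. The probability of a trajectory is a product of factors $q/(2Z(r))$ and $\al/(2Z(r)(\nu_r-1))$, where $\nu_r$ is the number of vertices holding the opinion of the root. Hence the two trajectories are equally likely, which proves the claim.

Given $\mathcal G_t$, the label of the edge selected at step $t$, the end chosen as its root and the type of the step are independent of the unrecorded targets. Condition on these choices as well and, if the selected edge is a bridge, on its target. This determines the flipping vertex, if there is one. By the claim, every other bridge has this vertex as its target with probability at most $2\rho/N$.

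Let $\xi_t$ be the minimum of $100$ and the contribution of step $t$ to $R$. It is $\mathcal G_{t+1}$-measurable, and we have shown that
\[
\E[\xi_t|\mathcal G_t]\le\frac{2\rho}{N}\sum_{j\in U(t)}f_jn_j(t).
\]
On $\mathcal E$ no vertex is the target of more than $100$ bridges, so $R=\sum_{t<T}\xi_t$. Moreover, $n_j(t)\le2\Gamma$ by (\ref{degwin}). The assertion now follows from (\ref{two}) with $\beta=100$.
\end{proof}

\end{document}
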